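\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\bQp}{\overline{\mathbb{Q}}_p}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\bM}{\overline{\mathscr{M}}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\rW}{\mathrm{W}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rH}{H}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
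\theoremstyle{definition}
\newtheorem{secnumber}[theorem]{}
\numberwithin{equation}{theorem}

\title{Slopes of typical $F$-isocrystals and cusp forms on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
V. Lafforgue bounded the Newton polygons of an irreducible local system on a curve over a finite field by half the sum of the positive roots. We show that on every projective curve of genus at least two over $\mathbb{F}_{p^m}$, this bound can be multiplied by a constant smaller than $1$, at all points simultaneously, after discarding a proportion of the irreducible $F$-isocrystals which decays exponentially in $m$. The constants depend only on the rank and the genus. We also prove a variant for cusp forms on simply connected groups.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{KX}, Kedlaya and Xu establish Drinfeld's lemma for $F$-isocrystals, with a view to attaching $p$-adic Langlands parameters to cusp forms over a function field of characteristic $p$. The basic invariant of such a parameter is its Newton polygon, which records the $p$-adic sizes of the Hecke eigenvalues. We study this polygon for a typical cusp form. Our arguments are independent of the results of \cite{KX}.

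\begin{secnumber}\label{sss:intro}
Let $X$ be a smooth, projective, geometrically connected curve of genus $g\ge 2$ over $k=\mathbb{F}_q$, where $q=p^m$. Let $\EE$ be an $F$-isocrystal of rank $n$ on $X$ with coefficients in $\bQp$. Its \emph{slopes} $a_1^x\le\dots\le a_n^x$ at a closed point $x$ are the numbers $v(\alpha)/v(q_x)$, where $\alpha$ runs through the Frobenius eigenvalues at $x$. Suppose $\EE$ is irreducible with determinant of finite order. Sharpening a conjecture of Deligne \cite[1.2.10(iv)]{De}, V.~Lafforgue \cite{VL11} proved an estimate which amounts to
\begin{equation}\label{eq:Lafforgue}
a_1^x+\dots+a_i^x\ \ge\ -\frac{i(n-i)}{2},\qquad 0<i<n.
\end{equation}
Drinfeld and Kedlaya \cite{DK} refined it by showing that consecutive generic slopes differ by at most $1$.

Let $\Irr_n(X)$ be the set of such $\EE$, taken up to twist by rank one objects on $\operatorname{Spec}k$. By Abe's theorem \cite{Abe}, it is also the set of everywhere unramified cuspidal representations of $\GL_n$ up to inertial twist. Set $D=n^2(g-1)+1$. A theorem of Yu \cite[Th\'eor\`eme 1.1]{Yu}, due to Drinfeld for $n=2$, gives
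\begin{equation}\label{eq:Yu}
|\Irr_n(X)|\ \ge\ q^{D}-O_{n,g}(q^{D-1/2}).
\end{equation}

The right side of \eqref{eq:Lafforgue} plays the role of a Hodge polygon. By analogy with ordinary varieties, one might expect equality at most points, for most $\EE$. The opposite happens when $m$ is large.
\end{secnumber}

\begin{theorem}\label{t:GLn}
Let $n,g\ge 2$. There exist constants $\varepsilon,c\in(0,1)$ and $A>0$, depending only on $n$ and $g$, with the following property. For every $q=p^m$ and every curve $X$ of genus $g$ over $\mathbb{F}_q$, all but at most $Ac^mq^D$ elements of $\Irr_n(X)$ satisfy
\[
a_1^x+\dots+a_i^x\ \ge\ -(1-\varepsilon)\,\frac{i(n-i)}{2}
\]
for all closed points $x$ of $X$ and all $0<i<n$.
\end{theorem}

By \eqref{eq:Yu}, the proportion of exceptions is $O(c^m)$. No condition is imposed on the curve or on the characteristic. For instance, one may fix a curve over $\mathbb{F}_2$ and extend the constant field.

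In automorphic terms, on a non-exceptional form every Hecke operator $T_{x,i}$ with $0<i<n$ has an eigenvalue divisible by $q_x^{\varepsilon/2}$. Thus, as $m\to\infty$, almost all unramified cusp forms are supersingular modulo $p$ at every place. Via \cite{LL}, the theorem applies equally to $\ell$-adic local systems.

\begin{secnumber}\label{sss:intro G}
The method also applies to other groups. Let $G$ be a split, almost simple, simply connected group with center $Z$ and split maximal torus $T$, and let $\rho$ be half the sum of the positive roots. The finite group $\rH^1(k,Z)$ acts on $\Bun_G(k)$ by twisting. Let $\mathcal{A}_G(X)$ be the space of $\bQp$-valued cusp forms on $\Bun_G(k)$ invariant under this action. The invariance is automatic when $|Z|$ is prime to $q-1$, in particular for $G_2$, $F_4$ and $E_8$.

A Hecke eigenform has a Satake parameter $\gamma_x\in\widehat{T}(\bQp)$ at each $x$. Its \emph{Newton point} $\nu_x\in X^*(T)_{\mathbb{Q}}$ is the dominant conjugate of the linear form $\lambda\mapsto v(\lambda(\gamma_x))/v(q_x)$.
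\end{secnumber}

\begin{theorem}\label{t:G}
Let $g\ge2$ and set $D=(g-1)\dim G$. There exist constants $\varepsilon,c\in(0,1)$ and $A,p_0>0$, depending only on $G$ and $g$, with the following property. Let $X$ be a curve of genus $g$ over $\mathbb{F}_{q}$, where $q=p^m$ and $p\ge p_0$. In any basis of $\mathcal{A}_G(X)$ consisting of Hecke eigenforms, all but at most $Ac^mq^D$ members satisfy $\nu_x\le(1-\varepsilon)\rho$ in the dominance order, for all closed points $x$.
\end{theorem}

\begin{secnumber}
Here is an outline of the paper.

In \S\ref{s:degree} we show that the generic Newton polygon of an $F$-isocrystal is determined by the closed points of degree at most $d_0$, where $d_0$ depends only on the rank and the genus. This is where the crystalline parameter is used. It reduces both theorems to Hecke operators at points of bounded degree.

Such an operator is built from sums over \emph{Hecke lines}, on which the theta line bundle has degree one. We test these sums on Teichm\"uller lifts of monomials in sections of powers of that bundle. In \S\ref{s:sums} we see that every position at which all the exponents have a block of small base $p$ digits contributes a factor of $p$ to the sum. Almost all monomials have at least $\varepsilon_0m$ such positions, for a constant $\varepsilon_0>0$.

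In \S\ref{s:Bun} we show that $O(q^D)$ monomials span almost all functions on the relevant set of bundles, uniformly in $X$. It follows in \S\ref{s:Hecke} that almost all elementary divisors of a Hecke operator are divisible by $q^{\varepsilon_0}$. Comparing Newton and Hodge polygons then gives the theorems.
\end{secnumber}

\begin{secnumber}
Several of these ideas have earlier sources. Guo, Kopparty and Sudan \cite{GKS} observed that almost all monomials on an affine space over $\mathbb{F}_{p^m}$ have low degree on every line because of gaps in their digits; this underlies their lifted Reed--Solomon codes. The estimate for character sums in \S\ref{s:sums} is a form of a theorem of Wan \cite{Wan}, which Chandler, Sin and Xiang \cite{CSX} used to compute the elementary divisors of incidence matrices in projective space. What is added here is the passage from linear spaces to stacks of bundles.

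Section \ref{s:degree} is a variant of the bounds on jumping loci and lattices of Tsuzuki \cite{Ts} and Kedlaya \cite{Ke1,Ke2}. We give a proof because we need a constant independent of $q$ and of the coefficient field. Abe and Yu \cite{AY} count $F$-isocrystals as periodic points of the Verschiebung. Our count takes place on the automorphic side.

Our results have the following limits. They are one-sided, the constants are not explicit, and we do not determine a limiting polygon. In Theorem \ref{t:G}, the quantity $q^D$ is the order of magnitude of the number of stable $G$-bundles, but we do not prove the analogue of \eqref{eq:Yu}; that theorem therefore bounds the number of exceptions rather than their proportion. Finally, we do not address the construction of $p$-adic excursion operators which motivated \cite{KX}.
\end{secnumber}

\textbf{Notations}: Let $\rW=\rW(k)\subset\bQp$ be the ring of Witt vectors, $[\,\cdot\,]\colon k\to\rW$ the Teichm\"uller map, and $v$ the valuation with $v(p)=1$. For a closed point $x$, we write $k_x$ for its residue field and $q_x=|k_x|$. We fix isomorphisms $\bQp\simeq\mathbb{C}\simeq\overline{\mathbb{Q}}_\ell$ for some $\ell\ne p$.

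Curves are smooth, projective and geometrically connected, of genus $g\ge2$. Frobenius structures are taken with respect to the $q$-th power map. We write $\mu_{\max}$ and $\mu_{\min}$ for the extreme Harder--Narasimhan slopes of a vector bundle.

\section{Slopes at points of bounded degree}\label{s:degree}

\subsection{Bounded lattices}
The goal of this section is the following result.

\begin{theorem}\label{t:degree}
For $N\ge1$ and $g\ge2$ there is an integer $d(N,g)$ with the following property. For every $F$-isocrystal $\EE$ of rank $N$ on a curve $X$ of genus $g$ over a finite field, the function $x\mapsto a_1^x$ on closed points attains its minimum at a point of degree at most $d(N,g)$.
\end{theorem}

\begin{secnumber}\label{sss:lattices}
After a constant twist, we may assume that the smallest generic slope of $\EE$ is $0$. By Grothendieck's specialization theorem \cite[2.3.1]{Ka}, all slopes at closed points are then nonnegative. We must find a point of bounded degree with a unit Frobenius eigenvalue.

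Suppose $\EE$ has coefficients in a finite extension of $\rW[1/p]$ with ring of integers $O$, uniformizer $\varpi$ and residue field $k'$. Choose a smooth projective lift of $X$ over $\rW$, and let $\mathfrak{Y}$ be its base change to $O$. Let $Y=X_{k'}$, and let $F\colon Y\to Y$ be the $k'$-linear extension of the Frobenius of $X$. By GAGA, we may view $\EE$ as a vector bundle with connection on the generic fiber of $\mathfrak{Y}$.

By a \emph{lattice} we mean a vector bundle $\MM$ on $\mathfrak{Y}$ with $\MM[1/p]=\EE$, which is a crystal (that is, it is stable under $\nabla$ and has nilpotent $p$-curvature), and which satisfies $\Phi(F^*\MM)\subset\MM$ for the Frobenius structure $\Phi$.

Lattices exist, as in \cite[2.6.1]{Ka}. Indeed, take any locally free crystal $\MM_0\subset\EE$ of full rank which is stable under $O$. Since the generic slopes are nonnegative, $\sum_j\Phi^j(F^{j*}\MM_0)$ is bounded at the generic point of $Y$, hence everywhere. Its reflexive hull is a lattice.

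The reduction $\bM=\MM/\varpi$ of a lattice is a vector bundle of degree $0$ on $Y$, equipped with a connection and a map $\Phi\colon F^*\bM\to\bM$.
\end{secnumber}

\begin{prop}\label{p:lattice}
There exists a lattice $\MM$ such that the Harder--Narasimhan slopes of $\bM$ are bounded in absolute value in terms of $N$ and $g$.
\end{prop}

\begin{proof}
We use elementary modifications in the manner of Langton \cite{Lan}. In characteristic zero a horizontal subbundle has degree $0$, so no proper nonzero step of the Harder--Narasimhan filtration of $\EE$ is horizontal. Consecutive slopes of this filtration therefore differ by at most $2g-2$, and $\mu_{\max}(\EE)\le(N-1)(2g-2)$.

Put $\mathscr{A}=(\Omega^1_{\mathfrak{Y}/O})^{\otimes-N}$. Then $\rH^0(\EE\otimes\mathscr{A})=0$. Hence, for a lattice $\MM$, the module $\rH^0((\EE/\MM)\otimes\mathscr{A})$ is the torsion submodule of $\rH^1(\mathfrak{Y},\MM\otimes\mathscr{A})$. Let $t(\MM)<\infty$ be its length, and choose $\MM$ with $t(\MM)$ minimal.

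Set $b=(N+1)(2g-2)+4g+2$. Since $\deg\bM=0$, it suffices to show that $\mu_{\max}(\bM)\le b+N(2g-2)$. If this fails, the Harder--Narasimhan filtration of $\bM$ has a proper nonzero step $\NN$ with
\[
\mu:=\mu_{\min}(\NN)>b,\qquad \mu_{\max}(\bM/\NN)<\mu-(2g-2).
\]
The second inequality shows that $\NN$ is stable under $\nabla$. A bundle with $\mu_{\min}\ge2g$ is globally generated, so $\NN$ is a quotient of a direct sum of line bundles of degree $\lfloor\mu\rfloor-2g$. Therefore
\[
\mu_{\min}(F^*\NN)\ge q(\mu-2g-1)\ge\mu,
\]
and $\Phi(F^*\NN)\subset\NN$.

It follows that there is a lattice $\MM'$ with $\MM\subset\MM'\subset\varpi^{-1}\MM$ and $\MM'/\MM\simeq\NN$. As $\mu_{\min}(\NN\otimes\mathscr{A})>2g-2$, we have $\rH^1(\NN\otimes\mathscr{A})=0$ and $\rH^0(\NN\otimes\mathscr{A})\neq0$. The exact sequence
\[
0\to\NN\to\EE/\MM\to\EE/\MM'\to0
\]
now gives $t(\MM')<t(\MM)$, a contradiction.
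\end{proof}

\subsection{Points with a unit root}

\begin{secnumber}
\textit{Proof of Theorem \ref{t:degree}.}
Take $\MM$ as in Proposition \ref{p:lattice}. There is a line bundle $\mathscr{L}$ on $Y$, of degree $b'=b'(N,g)>0$, such that $\bM\otimes\mathscr{L}$ and $\bM^\vee\otimes\mathscr{L}$ are globally generated.

Let $\Phi_j\colon F^{j*}\bM\to\bM$ be the $j$-th iterate of $\Phi$. At the generic point, the images of the $\Phi_j$ decrease, and they are constant as soon as two consecutive ones agree. So $\Phi_j$ has the same generic rank $r_0$ for all $j\ge N$. We have $r_0\ge1$, since otherwise all generic slopes of $\EE$ would be positive.

Let $S\subset X(\bar k)$ be the set of points where $\Phi_{N+1}$ has rank less than $r_0$. By the choice of $\mathscr{L}$, there is a nonzero map $F^{(N+1)*}\mathscr{L}^{-r_0}\to\mathscr{L}^{r_0}$ which factors through $\wedge^{r_0}\Phi_{N+1}$. Thus $|S|\le2Nb'q^{N+1}$. Choose $d=d(N,g)$ such that
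\[
q^d-2gq^{d/2}>2dNb'q^{N+1}\qquad\text{for all }q\ge2.
\]
By the Weil bound, some $y\in X(\mathbb{F}_{q^d})$ has its $F$-orbit disjoint from $S$.

Consider the periodic sequence of linear maps $\Phi(y),\Phi(Fy),\Phi(F^2y),\dots$. Every product of $N+1$ consecutive terms has rank $r_0$. So does every product of $N$ consecutive terms, as its rank cannot exceed the generic one. The inequality
\[
\rk(PQR)\ge\rk(PQ)+\rk(QR)-\rk(Q)
\]
shows by induction that all longer products have rank $r_0$. Hence $\Phi_d(y)$ is not nilpotent. It is the reduction of a power of the Frobenius of $\EE$ at the closed point below $y$, which therefore has a unit eigenvalue. \hfill\qed
\end{secnumber}

\section{Character sums and digits}\label{s:sums}

\subsection{A $p$-adic estimate}

\begin{secnumber}
Write an integer $0\le a\le q-1$ with $m$ digits in base $p$. For $0\le j<m$, let $a^{(j)}$ be the integer obtained by rotating these digits upward by $j$ places. Then $a^{(j)}\equiv p^ja\pmod{q-1}$, and $a^{(j)}=0$ only if $a=0$. We set
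\[
\wt(a)=\frac1{q-1}\sum_{j=0}^{m-1}a^{(j)},
\]
which is the sum of the digits of $a$ divided by $p-1$.

The following is a form of Wan's theorem \cite{Wan}. We include a proof by the method of Ax \cite{Ax}.
\end{secnumber}

\begin{prop}\label{p:Wan}
Let $P_0,\dots,P_b\in k[t_1,\dots,t_N]$ have degrees at most $d_0,\dots,d_b$, and let $1\le a_i\le q-2$. Let $J$ be the set of indices $0\le j<m$ such that $\sum_id_ia_i^{(j)}<N(q-1)$. Then
\[
v\Big(\sum_{t\in k^N}\prod_{i=0}^b[P_i(t)]^{a_i}\Big)\ \ge\ |J|.
\]
\end{prop}

\begin{proof}
Let $\psi$ be a nontrivial additive character of $k$, and set $\mathsf{g}(a)=\sum_{u\in k^\times}[u]^{-a}\psi(u)$. For $1\le a\le q-2$, Stickelberger's theorem gives $v(\mathsf{g}(a))=\wt(a)$. For all $z\in k$ we have
\[
[z]^a=\mathsf{g}(a)^{-1}\sum_{u\in k^\times}[u]^{-a}\psi(uz),\qquad
\psi(z)=\sum_{h=0}^{q-1}c_h[z]^h,
\]
where $c_0=1$, $c_{q-1}=-q/(q-1)$, and $c_h=\mathsf{g}(h)/(q-1)$ otherwise. In all cases $v(c_h)=\wt(h)$.

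Write $P_i=\sum_\mu\kappa_{i\mu}t^\mu$. Apply the first formula to each $P_i(t)$, with a variable $u_i$, and the second to each $u_i\kappa_{i\mu}t^\mu$. Our sum becomes a sum, over families $(h_{i\mu})$ in $[0,q-1]$, of the terms
\[
\frac{\prod_{i,\mu}c_{h_{i\mu}}[\kappa_{i\mu}]^{h_{i\mu}}}{\prod_i\mathsf{g}(a_i)}
\cdot\prod_i\sum_{u\in k^\times}[u]^{\sum_\mu h_{i\mu}-a_i}
\cdot\prod_{l=1}^N\sum_{z\in k}[z]^{E_l},
\qquad E_l=\sum_{i,\mu}h_{i\mu}\mu_l.
\]
Consider a nonzero term. Then $\sum_\mu h_{i\mu}\equiv a_i$ and $E_l\equiv0$ modulo $q-1$. Since $0<a_i^{(j)}<q-1$, we can write
\[
\sum_\mu h_{i\mu}^{(j)}=a_i^{(j)}+(q-1)r_{ij},\qquad r_{ij}\in\mathbb{Z}_{\ge0}.
\]
The term has valuation $\sum_{i,j}r_{ij}+m\cdot|\{l:E_l=0\}|$. If some $E_l$ vanishes, this is at least $m\ge|J|$.

Otherwise, for all $l$ and $j$, the integer $\sum_{i,\mu}h_{i\mu}^{(j)}\mu_l$ is a positive multiple of $q-1$. Summing over $l$ gives
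\[
N(q-1)\le\sum_id_i\big(a_i^{(j)}+(q-1)r_{ij}\big).
\]
So for each $j\in J$, some $r_{ij}$ is positive.
\end{proof}

\subsection{Low indices}

\begin{secnumber}
Fix positive integers $D$ and $e$. For $a=(a_1,\dots,a_D)\in\{0,\dots,q-1\}^D$, we call an index $0\le j<m$ \emph{low} if
\begin{equation}\label{eq:low}
e\,\big(a_1^{(j)}+\dots+a_D^{(j)}+p^j\big)<q-1.
\end{equation}
The next lemma is in the spirit of \cite{GKS}.
\end{secnumber}

\begin{lemma}\label{l:digits}
There exist $\varepsilon_0,c\in(0,1)$ and $A_0>0$, depending only on $D$ and $e$, such that all but at most $A_0c^mq^D$ tuples $a$ have nonzero entries and at least $\varepsilon_0m$ low indices.
\end{lemma}

\begin{proof}
Let $\beta=1/(2e(D+1))$, and choose $h$ with $2^h\beta\ge1$. By enlarging $A_0$, we may assume $m\ge h$. Put $N=\lfloor m/h\rfloor\ge m/2h$, and choose $a$ uniformly at random.

For $j=0,h,\dots,(N-1)h$, consider the event that for every $i$, the top $h$ digits of $a_i^{(j)}$ form an integer smaller than $\lfloor\beta p^h\rfloor$. These $N$ events involve disjoint sets of digits, so they are independent. Each has probability at least $\eta=(\beta/2)^D$. If the event occurs for $j$, then $a_i^{(j)}<\beta q$ for all $i$, and $p^j\le p^{m-h}\le\beta q$. The left side of \eqref{eq:low} is then less than $q/2$, so $j$ is low.

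By Chernoff's inequality, the probability that fewer than $\eta N/2$ of the events occur is at most $\exp(-\eta N/8)$. The probability that some $a_i$ vanishes is at most $D2^{-m}$. We may take $\varepsilon_0=\eta/4h$.
\end{proof}

\section{Coordinates on stacks of bundles}\label{s:Bun}

\subsection{Hecke lines}

\begin{secnumber}\label{sss:cases}
We treat two cases in parallel.
\begin{itemize}
\item[(A)] $\Bun$ is the stack of vector bundles of rank $n$ and degree $n(g-1)$, and $D=n^2(g-1)+1$. We let $\mathsf{B}$ be the set of isomorphism classes in $\Bun(k)$, and we put $V_E=E$.
\item[(B)] $\Bun=\Bun_G$ for $G$ as in \S\ref{sss:intro G}, and $D=(g-1)\dim G$. We let $\mathsf{B}$ be the set of isomorphism classes in $\Bun(k)$ modulo $\rH^1(k,Z)$. We fix a faithful representation $V$ of $G$ over $\mathbb{Z}$, and write $V_E$ for the vector bundle associated to $E$.
\end{itemize}
The stack $\Bun$ is smooth and geometrically irreducible, of dimension $D-1$ in case (A) and $D$ in case (B).
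\end{secnumber}

\begin{secnumber}\label{sss:lines}
Let $x$ be a closed point of degree $d$, and put $\mathbb{P}_x=\Res_{k_x/k}\mathbb{P}^1$. Geometrically this is $(\mathbb{P}^1)^d$. A \emph{Hecke line at $x$} is a morphism $\iota\colon\mathbb{P}_x\to\Bun$ of the following form.

In case (A), we take bundles $E_0\subset E_1$ with $E_1/E_0\simeq k_x^2$ and $\deg E_0=n(g-1)-d$. Then $\iota$ sends a line in $k_x^2$ to its inverse image in $E_1$.

In case (B), let $\Gr$ be the affine Grassmannian of $G$ over $k_x$. A \emph{line} in $\Gr$ is a translate of the one-dimensional Schubert variety by an element of $G(k_x(\!(t)\!))$. A point of $\Bun(k)$, trivialized on the formal disc at $x$, defines a morphism $\Res_{k_x/k}\Gr\to\Bun$. We take for $\iota$ its restriction to a line.

In both cases, the pullback of $\det\mathrm{R}\Gamma(X,V_E)^{-1}$ by $\iota$ is geometrically $\OO(\delta,\dots,\delta)$. Here $\delta$ is the degree of a relative determinant of lattices on a projective line defined over $\mathbb{Z}$, so it is independent of $X$, $x$ and $p$. In case (A) we have $\delta=1$, and in case (B) it is the Dynkin index of $V$ \cite{KNR}.
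\end{secnumber}

\begin{prop}\label{p:coordinates}
Fix the group, the genus $g$, and an integer $d_0$. There exist positive integers $A_1,e,r$, and in case \textnormal{(B)} an integer $p_0$, with the following property. Let $X$ be a curve of genus $g$ over $k$, with $p\ge p_0$ in case \textnormal{(B)}. Then there exist an open substack $\cB\subset\Bun$ of finite type, a line bundle $\theta$ on $\cB$, sections
\[
s\in\rH^0(\cB,\theta),\qquad u_1,\dots,u_D,w_1,\dots,w_r\in\rH^0(\cB,\theta^{e}),
\]
and a subset $\Sigma^\circ$ of the set $\Sigma\subset\mathsf{B}$ of classes lying in $\cB$, such that:
\begin{itemize}
\item[(a)] Cusp forms on $\mathsf{B}$ vanish outside $\Sigma$.
\item[(b)] Let $\iota$ be a Hecke line at a point of degree at most $d_0$ which meets $\cU=\{s\neq0\}\subset\cB$. Then $\iota$ factors through $\cB$, and $\iota^*\theta$ is geometrically $\OO(1,\dots,1)$.
\item[(c)] We have $|\Sigma\setminus\Sigma^\circ|\le A_1q^{D-1}$.
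\item[(d)] The set $\Sigma^\circ$ lies in $\cU$. Every function $\Sigma^\circ\to k$ belongs to $\sum_{l}k[y_1,\dots,y_D]z_l$, where $y_i=u_i/s^e$ and $z_l=w_l/s^e$.
\end{itemize}
\end{prop}

The proof takes up the rest of this section.

\subsection{The case of a single curve}

\begin{lemma}\label{l:field}
Let $X$ be a curve over a field $\kappa$, of characteristic zero in case \textnormal{(B)}. There exist a line bundle $\theta$ on $\Bun$ with $\theta^{\delta}\simeq\det\mathrm{R}\Gamma(X,V_E)^{-1}$, a section $s$ of $\theta$, and a nonempty open substack $\cV$ of $\cU=\{s\ne0\}$, such that:
\begin{itemize}
\item[(i)] The bundle $V_E$ is semistable for every point $E$ of $\cU$.
\item[(ii)] Finitely many regular functions on $\cU$ separate the isomorphism classes of geometric points of $\cV$.
\item[(iii)] The automorphism group of a geometric point of $\cV$ is $\mathbb{G}_m$ in case \textnormal{(A)}, and $Z$ in case \textnormal{(B)}.
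\item[(iv)] The inertia stack of $\Bun\setminus\cV$ has dimension at most $D-1$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Case} (A). Let $s$ be the canonical section of $\theta=\det\mathrm{R}\Gamma(X,E)^{-1}$, so that $\cU$ is the locus where $\rH^0(E)=\rH^1(E)=0$. This locus is nonempty, as it contains direct sums of general line bundles of degree $g-1$. Its points are semistable by Riemann--Roch. Let $\cV$ be its stable locus. This gives (i) and (iii).

For (ii) we describe $\cU$ by matrices, as in \cite{VdB}. Choose a finite map $\pi\colon X\to\mathbb{P}^1$. For $E$ in $\cU$ we have $\pi_*E=H\otimes\OO(-1)$, where $H=\rH^0((\pi_*E)(1))$ has dimension $N=n\deg\pi$ and commutes with base change. Choose $j$ such that $(\pi_*\OO_X)(j)$ is globally generated. The $\pi_*\OO_X$-module structure, and hence $E$, is determined by a linear map
\[
\rH^0((\pi_*\OO_X)(j))\to\End(H)\otimes\rH^0(\OO(j)),
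\]
that is, by a finite tuple of endomorphisms of $H$. A subspace of $H$ stable under this tuple defines a subsheaf of $E$ with Euler characteristic zero. So the tuple acts irreducibly if $E$ is stable.

Two nonisomorphic irreducible tuples, over an algebraically closed field, together generate $\End(H)\times\End(H')$. This algebra is then spanned by the words of length at most $2N^2$, so one such word has different traces on $H$ and $H'$. The traces of these words are the functions required in (ii).

We turn to (iv), over $\bar\kappa$. Scalar automorphisms contribute dimension $\dim(\Bun\setminus\cV)+1\le D-1$. It remains to bound the dimension of the stack of pairs $(E,\phi)$ with $\phi$ a nonscalar endomorphism. We argue as in \cite{Lau}.

Suppose first that $\phi$ is a nilpotent endomorphism of a bundle of any rank. The kernels of its powers form a flag of subbundles, with graded pieces of ranks $r_j$. Let $\mathfrak{p}\supset\mathfrak{n}$ be the bundles of endomorphisms which preserve, respectively lower, this flag. Deformations of the flagged bundle together with $\phi\in\rH^0(\mathfrak{n})$ are governed by the complex $[\,\cdot\,,\phi]\colon\mathfrak{p}\to\mathfrak{n}$. This map is generically surjective, because the centralizer of $\phi$ has rank $\sum r_j^2=\rk(\mathfrak{p}/\mathfrak{n})$. So the obstruction group vanishes, and the deformation stack has dimension
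\[
\chi(\mathfrak{n})-\chi(\mathfrak{p})=(g-1)\sum r_j^2.
\]

For general $\phi$, we apply this to each generalized eigenbundle. All the ranks $r_j$ together form a partition of $n$ into $L$ parts, and $L\ge2$ since $\phi$ is not scalar. There are at most $L$ eigenvalues. The dimension is therefore at most
\[
L+(g-1)\big(n^2-L(L-1)\big)\le(g-1)n^2=D-1.
\]

\emph{Case} (B). Here we collect known results in characteristic zero. The Picard group of $\Bun_{\bar\kappa}$ is generated by a line bundle $\theta$ of degree one on lines \cite{Fa03}. It descends to $\kappa$, because $\Bun$ has a rational point and only constant regular functions. The Verlinde formula \cite{Fa94} gives $\rH^0(\theta)\ne0$. Any section of $\theta$ vanishes at the unstable bundles by the Hilbert--Mumford criterion \cite{He}, and $V_E$ is semistable when $E$ is. So any $s\neq0$ satisfies (i).

A power of $\theta$ descends to a very ample bundle on the moduli space of semistable bundles, and its sections extend to $\Bun$ \cite{KNR}. Dividing a basis of these sections by the corresponding power of $s$, we get functions on $\cU$ which separate stable bundles. The stable bundles with automorphism group $Z$ form a dense open substack \cite[Theorem II.6]{Fa93}. Its intersection $\cV$ with $\cU$ satisfies (ii) and (iii).

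Finally, for every $j>0$, the locus where the automorphism group has dimension $j$ has codimension greater than $j$ \cite[Proposition 2.1.2]{BD}. This gives (iv).
\end{proof}

\subsection{Uniformity}

\begin{secnumber}
\textit{Proof of Proposition \ref{p:coordinates}.}
We take $\cB=\{E:\mu_{\max}(V_E)\le b\}$, for a constant $b\ge g-1$ chosen as follows.

By reduction theory \cite{Ha}, every $E\in\Bun(k)$ has a Borel reduction in which all simple roots have degree at least $-2g$. Suppose the degree of one simple root exceeds a suitable constant, depending only on the group and on $g$. Then all roots in the unipotent radical of the corresponding maximal parabolic have degree greater than $2g-2$. The constant term of a function $f$ at the induced Levi bundle is then a nonzero multiple of $f(E)$, so cusp forms vanish at $E$. Hence (a) holds for $b$ large.

Two geometric points $E,E'$ of a Hecke line at $x$ satisfy $V_{E'}\subset V_E(Cx)$, where $C$ depends only on the group and on $V$. We take $b\ge g-1+Cd_0$. Then $\cB$ contains every Hecke line at a point of degree at most $d_0$ on which some $V_E$ is semistable.

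Let $\mathcal{H}$ be the scheme over $\mathbb{Z}$ of tricanonically embedded curves of genus $g$. It is of finite type, and every curve of genus $g$ over $k$ comes from a $k$-point of $\mathcal{H}$. The stacks $\cB$ form a family over $\mathcal{H}$, which is the quotient of a scheme of finite type by some $\GL_N$.

Let $\xi$ be a point of $\mathcal{H}$ with residue field $\kappa$, of characteristic zero in case (B). Apply Lemma \ref{l:field} to the curve over $\kappa$. By (i) we have $\cU\subset\cB$. The functions in (ii) generate a domain $R$, of dimension at most $D$ by (iii). By Noether normalization,
\[
R=\sum_{l=1}^r\kappa[y_1,\dots,y_D]z_l
\]
for suitable $y_i,z_l\in R$. Since $\cB$ is quasi-compact, for some $e$ the products $s^ey_i$ and $s^ez_l$ extend to sections $u_i$ and $w_l$ of $\theta^e$ on $\cB$.

We spread out these data over a dense open subscheme $\mathcal{H}_\xi$ of the closure of $\xi$. We include $\cV$, the isomorphism for $\theta^\delta$, and the finitely many identities which express $1$, the products $z_lz_{l'}$ and the functions of (ii) as elements of $\sum\kappa[y]z_l$. Properties (i)--(iv), restricted to $\cB$, are constructible conditions on the base. After shrinking $\mathcal{H}_\xi$, they hold on every fiber.

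By noetherian induction, finitely many $\mathcal{H}_\xi$ cover $\mathcal{H}$ in case (A), and $\mathcal{H}_{\mathbb{Q}}$ in case (B). In case (B), the complement of their union is constructible and has empty generic fiber, so it lies over finitely many primes. This determines $p_0$, which we also take larger than $|Z|$. We may use common values of $e$ and $r$ on all the pieces.

Now let $X$ come from a $k$-point of some $\mathcal{H}_\xi$, and let $\Sigma^\circ$ be the set of classes lying in $\cV$. Assertion (b) follows from (i), the choice of $b$, and \S\ref{sss:lines}.

By (iii), two $k$-points of $\cV$ which are geometrically isomorphic have the same class in $\mathsf{B}$. So $\sum k[y]z_l$ is a $k$-algebra of functions which separates the points of the finite set $\Sigma^\circ$. This gives (d).

Finally, write the inertia stack of $\cB\setminus\cV$ as $[P/\GL_N]$. The number of isomorphism classes of $k$-points of $\cB\setminus\cV$ is the groupoid cardinality of the $k$-points of this inertia stack, namely $|P(k)|/|\GL_N(k)|$. The scheme $P$ varies in a family of finite type, and $\dim P\le D-1+N^2$ by (iv). This gives (c). \hfill\qed
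\end{secnumber}

\section{Divisibility of Hecke operators}\label{s:Hecke}

\subsection{Sums over Hecke lines}
We keep the setting of Proposition \ref{p:coordinates}. We regard elements of $\rW^\Sigma$ as functions on $\mathsf{B}$ which vanish outside $\Sigma$. For a Hecke line $\iota$, we put
\[
\langle f,\iota\rangle=\sum_{t\in\mathbb{P}^1(k_x)}f(\iota(t)).
\]
Let $\varepsilon_0,c,A_0$ be the constants given by Lemma \ref{l:digits} for $D$ and $e$. We may assume $c\ge1/2$, and we set
\[
\Delta=(A_1+rA_0)\,c^mq^D.
\]

\begin{theorem}\label{t:lines}
The $\rW$-module $\rW^\Sigma$ has a direct summand $\mathsf{N}$, of corank at most $\Delta$, such that $v(\langle f,\iota\rangle)\ge\varepsilon_0m$ for all $f\in\mathsf{N}$ and all Hecke lines $\iota$ at points of degree at most $d_0$.
\end{theorem}

\begin{proof}
For $a\in\{0,\dots,q-1\}^D$ and $1\le l\le r$, define
\[
f_{a,l}=[z_l]\prod_{i=1}^D[y_i]^{a_i}\quad\text{on }\cU(k),\qquad f_{a,l}=0\quad\text{elsewhere}.
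\]
Call $a$ \emph{good} if its entries are nonzero and it has at least $\varepsilon_0m$ low indices.

By Proposition \ref{p:coordinates}(d), the reductions of the $f_{a,l}$ span $k^{\Sigma^\circ}$. By Lemma \ref{l:digits}, those with $a$ good span a subspace of codimension at most $rA_0c^mq^D$. Choose among them a basis of this subspace, and let $\mathsf{N}$ be the span of the chosen $f_{a,l}$. These functions are independent modulo $p$, so $\mathsf{N}$ is a direct summand. Its corank is at most $\Delta$, by Proposition \ref{p:coordinates}(c) and the inequality $q^{-1}\le c^m$.

It remains to bound $\langle f_{a,l},\iota\rangle$ for $a$ good and $\iota$ a Hecke line at a point $x$ of degree $d\le d_0$. If $\iota$ does not meet $\cU$, the sum is zero. Otherwise $\iota^*\theta$ is isomorphic to the norm of $\OO(1)$, by Proposition \ref{p:coordinates}(b) and Hilbert's Theorem 90. The sections $s,u_1,\dots,u_D,w_l$ thus become homogeneous polynomials $P_0,P_1,\dots,P_{D+1}$ on the $k$-vector space $k_x^2$, which has dimension $2d$. Their degrees are $d,de,\dots,de$.

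Put $a_{D+1}=1$, and define $0\le a_0\le q-2$ by
\[
a_0\equiv-e(a_1+\dots+a_{D+1})\pmod{q-1}.
\]
For a low index $j$ we have $0<e\sum_{i\ge1}a_i^{(j)}<q-1$, and therefore
\begin{equation}\label{eq:type one}
a_0^{(j)}+e\sum_{i\ge1}a_i^{(j)}=q-1.
\end{equation}
Since a low index exists, all the $a_i$ lie in $[1,q-2]$. It follows that
\[
\sum_{t\in k_x^2}\ \prod_{i=0}^{D+1}[P_i(t)]^{a_i}=(q_x-1)\,\langle f_{a,l},\iota\rangle.
\]
By \eqref{eq:type one}, the weighted sum in Proposition \ref{p:Wan} at a low index equals $d(q-1)$, which is less than $2d(q-1)$. So the valuation is at least the number of low indices.
\end{proof}

\begin{secnumber}\label{sss:operators}
Let $\mathsf{M}$ be the module of $\rW$-valued cusp forms on $\mathsf{B}$. By Proposition \ref{p:coordinates}(a), it is a saturated submodule of $\rW^\Sigma$. We say that an endomorphism $S$ of $\mathsf{M}$ is \emph{built from lines} if every value $(Sf)(E)$ is congruent modulo $q$ to a $\rW$-linear combination of sums $\langle f,\iota\rangle$, for Hecke lines $\iota$ at points of degree at most $d_0$.
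\end{secnumber}

\begin{cor}\label{c:eigen}
Let $S_1,\dots,S_b$ be endomorphisms of $\mathsf{M}$ built from lines. In any linearly independent family of joint eigenvectors in $\mathsf{M}\otimes\bQp$, all but at most $2\Delta$ members have all their eigenvalues of valuation greater than $\varepsilon_0m/2$.
\end{cor}

\begin{proof}
Suppose $N$ members have an eigenvalue of valuation at most $\varepsilon_0m/2$. Since $\bar k$ is infinite, there is a combination $S=\sum\zeta_jS_j$ with $v(\zeta_j)\ge0$ whose eigenvalue on each of these members has valuation at most $\varepsilon_0m/2$. Then $\wedge^NS$ has an eigenvalue of valuation at most $N\varepsilon_0m/2$.

On the other hand, $\mathsf{M}\cap\mathsf{N}$ is a direct summand of $\mathsf{M}$ of corank at most $\Delta$. In a basis adapted to it, all but at most $\Delta$ columns of $S$ have valuation at least $\varepsilon_0m$, by Theorem \ref{t:lines}. So the entries of $\wedge^NS$ have valuation at least $(N-\Delta)\varepsilon_0m$. Hence $N\le2\Delta$.
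\end{proof}

\subsection{The general linear group}

\begin{secnumber}\label{sss:Hecke GLn}
For a function $f$ on bundles of rank $n$, let $(T_{x,i}f)(E)=\sum f(E')$, where the sum is over all $E'\subset E$ with $E/E'\simeq k_x^i$. For $0<i<n$, the operator
\[
S_{x,i}=T_{x,n}^{-i}\,T_{x,i}^{\,n}
\]
preserves the degree, so it acts on the module $\mathsf{M}$ of case (A).

It is built from lines if $\deg x\le d_0$. Indeed, $(T_{x,i}f)(E)$ is the sum of $f$ over the $k_x$-points of a Grassmannian, and the projective lines in this Grassmannian are Hecke lines. Each point lies on
\[
|\mathbb{P}^{i-1}(k_x)|\cdot|\mathbb{P}^{n-i-1}(k_x)|
\]
of them, and this number is a unit in $\rW$. The remaining factors of $S_{x,i}$ have integer matrices.
\end{secnumber}

\begin{secnumber}
\textit{Proof of Theorem \ref{t:GLn}.}
Take $d_0=\max_i d\big(\binom ni,g\big)$, with the notation of Theorem \ref{t:degree}.

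Fix a line bundle $L$ of degree one on $X$. By \cite[Theorem 4.2.2]{Abe}, each class in $\Irr_n(X)$ has a representative $\EE$ corresponding to an unramified cuspidal representation $\pi$ whose central character is trivial on $L$. We normalize the correspondence so that $T_{x,i}$ acts on the spherical vector $\phi_\pi$ by
\[
t_{x,i}=q_x^{i(n-i)/2}\,\Tr(\mathrm{Frob}_x\mid\wedge^i\EE).
\]
The number $t_{x,n}$ is a root of unity.

Let $f_\pi\in\mathsf{M}\otimes\bQp$ be the restriction of $\phi_\pi$ to bundles of degree $n(g-1)$. The first Whittaker coefficient of $\phi_\pi$ is nonzero, and it is an integral over bundles of degree $n(n-1)(g-1)$. Tensoring with a power of $L$ shows that $f_\pi\ne0$. Moreover, $f_\pi$ determines $\sum_{\zeta^n=1}\zeta^{\deg}\phi_\pi$, which lies in the sum of the inertial twists of $\pi$. Hence the $f_\pi$ attached to distinct classes are linearly independent.

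The eigenvalue of $S_{x,i}$ on $f_\pi$ has valuation $n\,v(t_{x,i})$. By Corollary \ref{c:eigen}, all but $2\Delta$ classes satisfy $v(t_{x,i})>\varepsilon_0m/2n$ whenever $\deg x\le d_0$ and $0<i<n$. Put $\varepsilon=4\varepsilon_0/(n^3d_0)$. Since $i(n-i)/2\le n^2/8$, for these classes and these points we get
\[
\frac{v(\Tr(\mathrm{Frob}_x\mid\wedge^i\EE))}{v(q_x)}\ \ge\ -(1-\varepsilon)\frac{i(n-i)}2,\qquad0\le i\le n.
\]
The right side is a convex function of $i$, so it is also a lower bound for the Newton polygon $i\mapsto a_1^x+\dots+a_i^x$. This last sum is the smallest slope of $\wedge^i\EE$ at $x$. Theorem \ref{t:degree} extends the bound to all closed points. \hfill\qed
\end{secnumber}

\subsection{Simply connected groups}

\begin{secnumber}
We work in case (B). For a dominant cocharacter $\lambda$ of $T$, let $V_\lambda$ be the irreducible representation of $\widehat{G}$ with highest weight $\lambda$. Let $S_{x,\lambda}$ be the Hecke operator whose eigenvalue on an eigenform is
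\[
q_x^{\langle\rho,\lambda\rangle}\Tr(\gamma_x\mid V_\lambda).
\]
By the Lusztig--Kato formula \cite[\S4]{Gr}, it is given by an integer-valued function on $\Gr(k_x)$, supported on the Schubert variety $\Gr_{\le\lambda}$. The values of this function are Kazhdan--Lusztig polynomials in $q_x$, with constant term $1$. In particular, $S_{x,\lambda}$ acts on $\mathsf{M}$.
\end{secnumber}

\begin{lemma}\label{l:Schubert}
If $\lambda\ne0$ and $\deg x\le d_0$, then $S_{x,\lambda}$ is built from lines.
\end{lemma}

\begin{proof}
It suffices to show that the characteristic function of $\Gr_{\le\lambda}(k_x)$ is congruent modulo $q_x$ to a sum of characteristic functions of lines. Let $w=s_1\cdots s_l$ be a reduced expression of the shortest element of the affine Weyl group whose Iwahori orbit is dense in $\Gr_{\le\lambda}$. Then $l\ge1$, and $s_l$ is the affine simple reflection. The associated Demazure variety is therefore a $\mathbb{P}^1$-bundle whose fibers map isomorphically to lines in $\Gr$. So the pushforward to $\Gr(k_x)$ of the constant function $1$ is a sum of characteristic functions of lines.

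We compute this pushforward modulo $q_x$. In the Iwahori--Hecke algebra,
\[
(1+T_{s_1})\cdots(1+T_{s_l})\equiv\sum_{w'\le w}T_{w'}\pmod{q_x}.
\]
The cell of $w'$ in the affine flag variety is fibered in affine spaces over its image in $\Gr$. These fibers are points exactly when $w'$ is minimal in its coset modulo the finite Weyl group. Hence the pushforward is congruent to $1$ on $\Gr_{\le\lambda}(k_x)$, and it vanishes elsewhere.
\end{proof}

\begin{secnumber}
\textit{Proof of Theorem \ref{t:G}.}
Choose positive multiples $\lambda_i\in X_*(T)$ of the fundamental coweights, and put $d_0=\max_id(\dim V_{\lambda_i},g)$. Let $\Lambda$ be the finite set of nonzero highest weights occurring in the exterior powers of the $V_{\lambda_i}$. Set
\[
\varepsilon=\frac{\varepsilon_0}{2d_0\max_{\mu\in\Lambda}\langle\rho,\mu\rangle}.
\]
By Lemma \ref{l:Schubert} and Corollary \ref{c:eigen}, all but $2\Delta$ members of the basis satisfy
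\[
v(\Tr(\gamma_x\mid V_\mu))\ge-(1-\varepsilon)\langle\rho,\mu\rangle\,v(q_x)
\]
for $\mu\in\Lambda$ and $\deg x\le d_0$. The inequality also holds for $\mu=0$.

Fix such an eigenform. Every highest weight of $\wedge^jV_{\lambda_i}$ is at most $j\lambda_i$. So the $j$-th coefficient of the characteristic polynomial of $\gamma_x$ on $V_{\lambda_i}$ has valuation at least $-(1-\varepsilon)j\langle\rho,\lambda_i\rangle v(q_x)$. Consequently, for $\deg x\le d_0$, every eigenvalue $\alpha$ of $\gamma_x$ on $V_{\lambda_i}$ satisfies
\begin{equation}\label{eq:final}
v(\alpha)/v(q_x)\ge-(1-\varepsilon)\langle\rho,\lambda_i\rangle.
\end{equation}

By \cite{VL18}, there is a semisimple $\ell$-adic $\widehat{G}$-local system on $X$ whose Frobenius classes have semisimple parts $\gamma_x$. Consider the lisse sheaf associated to it by $V_{\lambda_i}$. Each of its irreducible constituents has determinant of finite order after a constant twist, and hence has a crystalline companion by \cite{LL} and \cite{Abe}. We obtain an $F$-isocrystal on $X$ whose Frobenius eigenvalues at every $x$ are the eigenvalues of $\gamma_x$ on $V_{\lambda_i}$. Theorem \ref{t:degree} now extends \eqref{eq:final} to all closed points.

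Apply \eqref{eq:final} to the lowest weight $w_0\lambda_i$, where $w_0$ is the longest element of the Weyl group. This gives $\langle(1-\varepsilon)\rho-\nu_x,-w_0\lambda_i\rangle\ge0$ for all $i$, which means that $\nu_x\le(1-\varepsilon)\rho$. \hfill\qed
\end{secnumber}

\end{document}
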